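\documentclass[12pt]{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{fullpage}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{hypothesis}[thm]{Hypothesis}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\Qab}{\mathbb{Q}^{\mathrm{ab}}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Qlb}{\overline{\mathbb{Q}}_\ell}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbT}{\mathbb{T}}
\newcommand{\bbX}{\mathbb{X}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Gal}{\mathrm{Gal}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
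\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Frac}{Frac}

\begin{document}

\title{Motives with large monodromy: prescribing the gaps in the Hodge numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Griffiths transversality prevents a motive with large monodromy group and a gap in its Hodge numbers from moving in a family, while Galois deformation theory produces only regular Hodge--Tate weights. We show that nevertheless every pattern of gaps and multiplicities occurs. Given any sequence $(h_0, \ldots, h_w)$ of non-negative integers, for all large $N$ the sequence $(h_0+N, h_1, \ldots, h_{w-1}, h_w+N)$ is a Hodge vector of a motive, over a cyclotomic field and with cyclotomic coefficients, whose monodromy group is the full general linear group at every prime.
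\end{abstract}

\maketitle

\section{Introduction}
This paper studies the Hodge numbers of motives with large monodromy group. Serre's inverse problem for motivic Galois groups (\cite[\S 8]{serre}) has two halves, the group and its Hodge co-character. A good deal is now known about the first; in particular, all of the exceptional types occur (see \cite{yun}, \cite{bcelmp}, and the introduction to \cite{klm}). Much less is known about the second. In \cite{pat1}, Patrikis used deformation theory to construct geometric Galois representations with exceptional monodromy and widely spaced Hodge--Tate weights. He points out in \cite[\S 5]{pat2} that, because of Griffiths transversality, these cannot be fibres of a family, and he uses level-raising there to obtain consecutive weights instead. We go in the other direction, and ask which gaps can occur for representations that really do come from geometry.

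Let us make the question precise. Let $F \subset \CC$ be a cyclotomic field, and let $M$ be a pure motive over $F$, in the sense of Andr\'e (\cite{andre}), with coefficients in $F$. Suppose that $M$ has rank $d$ and is a summand of the degree $w$ cohomology of a smooth projective variety. For each embedding $\sigma \colon F \to \CC$ of the coefficient field, the \textit{Hodge vector} of $M$ at $\sigma$ is
\[
h(M, \sigma)= (h_0, \ldots, h_w), \qquad h_q= \dim \Gr^q (M_B \otimes_{F, \sigma} \CC),
\]
where $M_B$ is the Betti realization and $\Gr$ refers to the Hodge filtration. These vectors need not be symmetric. They record the multiplicities of the labelled Hodge--Tate weights of the $\lambda$-adic realizations $M_\lambda$. A \textit{gap} is a run of zeros between two non-zero entries. We say that $M$ has \textit{full monodromy} if, for every finite place $\lambda$ of $F$, the image of $\Gal(\Qb/F)$ acting on $M_\lambda$ is Zariski-dense in $\GL_d$. Its motivic Galois group is then $\GL_d$ as well.

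Which vectors are Hodge vectors of motives with full monodromy? Without a condition on the monodromy one can take sums of CM motives (see \cite{arapura}, and \cite{schreieder} for the related problem for varieties). For irreducible motives over $\Q$, Roberts and Rodriguez Villegas note that there seems not even to be a conjectural answer (\cite[\S 8]{rrv}). The systematic sources of examples with large monodromy are the following.
\begin{itemize}
\item Families, above all hypergeometric families (\cite{bh}, \cite{fedorov}, \cite{rrv}), give vectors without gaps. Their degenerate fibres give some vectors with short gaps.
\item Shimura varieties give regular vectors (all $h_q \leq 1$) with arbitrary gaps. The lifting theorems descended from Ramakrishna's method (\cite{pat1}, \cite{pat2}, \cite{fkp}) are also confined to regular weights, since in irregular weight the geometric deformation problem has negative expected dimension.
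\item Non-congruence modular forms give vectors $(a, 0, \ldots, 0, a)$ (\cite{scholl85}), and Scholl found examples with full symplectic monodromy (\cite{scholl06}).
\end{itemize}
This leaves open whether an irregular vector can have several long gaps, or an isolated entry between two long gaps. Our main result is that there is no restriction at all on the interior of the vector, once the two outer entries are large.

\begin{thm}\label{mainintro}
Let $w \geq 2$ and $\eta >0$. There is a constant $d_0(w, \eta)$ with the following property. Let $h=(h_0, \ldots, h_w)$ be a vector of non-negative integers with sum $d \geq d_0(w, \eta)$, such that
\[
\min(h_0, h_w) \geq \left( \frac{w-1}{2w}+ \eta \right) d.
\]
Then there are a cyclotomic field $F$ and a motive $M$ over $F$, with coefficients in $F$, that has full monodromy and has $h$ as one of its Hodge vectors.
\end{thm}

Since $\frac{w-1}{2w}< \frac{1}{2}$, the theorem covers a positive proportion of the vectors with any given pattern of gaps, and it implies:

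\begin{cor}\label{stable}
Let $(h_0, \ldots, h_w)$ be any vector of non-negative integers, with $w \geq 2$. For all large $N$, the vector $(h_0+N, h_1, \ldots, h_{w-1}, h_w+N)$ is a Hodge vector of a motive with full monodromy.
\end{cor}

Theorem \ref{main} below is an explicit version. It shows, for instance, that
\[
(36, 0, 0, 1, 0, 0, 0, 5, 0, 2, 36)
\]
is a Hodge vector of a motive with monodromy group $\GL_{80}$. As soon as $h$ has a gap, the motives we construct lie in no family with infinite monodromy (Remark \ref{rigid}).

The construction is a modification of Scholl's. His motives are the cohomology of a modular curve with coefficients in a symmetric power of the uniformizing local system. Their interior Hodge numbers vanish because the Kodaira--Spencer map is an isomorphism. We replace the cusps by cone points of very small angle, and twist by a rank one local system ramified at these points. The local exponents of the symmetric power at a cone point then form a short arithmetic progression, ordered by Hodge degree. If the twist is chosen so that an integer falls between two consecutive terms, the cone point contributes exactly one dimension to exactly one interior Hodge number. Different cone points can be adjusted independently.

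The remaining difficulty is to prove that the monodromy is large, since there is no family in which to apply Hilbert irreducibility. We instead let the exponents vary $\ell$-adically. At the origin of the resulting formal torus the Galois action over $\Qab$ is trivial, and its derivative is given by the Kummer characters of the numbers $1-\zeta$, for roots of unity $\zeta$. We show that the algebraic Lie algebra generated by these derivatives contains $\mf{sl}_d$; this is the technical heart of the paper. The conditions on the Hodge numbers are archimedean, and they turn out to be compatible with this $\ell$-adic genericity. The $\ell$-adic interpolation is an idea of Ihara (\cite{ihara}), and the role of Kummer characters as linking numbers is familiar from his theory (see \cite{ai}, \cite{kmt}). The Hodge numbers are computed by the method of Deligne and Zucker (\cite{zucker}; compare \cite{ds}).

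This is not a complete solution of the inverse problem. The outer entries must be large, the field $F$ depends on $h$, and the Hodge vectors at the remaining embeddings are not ours to choose. Moreover, we treat only $\GL_d$. In particular we cannot show that the $\mathrm{E}_8$-representations of \cite{pat1} are motivic.

\section{Kummer sheaves and the construction of the motives}\label{construction}
We begin by fixing notation for the rest of the paper. Fix $w \geq 2$ and a prime $p \geq 5$, and set $k=w-1$ and $n=2p$. Let $\ell=3$; all that matters is that $\ell \nmid n$. We regard $\Qb$ as a subfield of $\CC$, fix an isomorphism $\Qlb \cong \CC$, and write $\ee(a)= e^{2 \pi i a}$. Let $\omega= \ee(1/p)$, let $S= \mu_n= \mu_p \sqcup (-\mu_p)$, and fix a subset
\[
\Delta \subset \{-\omega^4, -\omega^5, \ldots, -\omega^{p-1}\} \subset S.
\]
Its cardinality $\delta$ can be any integer from $0$ to $p-4$. It serves only to adjust the rank of our motives, which will be
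\[
d= (n-2)w- \delta.
\]
Let $U= \bbP^1 \setminus S$ and $U^\circ= U \setminus \{0, \infty\}$, with coordinate $x$. Finally, let $\Gamma= \Gal(\Qb/\Qab)$.

If $g$ is a unit on a connected $\Qab$-scheme $Y$, Kummer theory gives a homomorphism $\kappa_g \colon \pi_1(Y) \to \widehat{\Z}(1) \cong \widehat{\Z}$. For $a \in \Q/\Z$ we write $g^a$ for the rank one local system $\gamma \mapsto \ee(a \kappa_g(\gamma))$. We choose the isomorphism $\widehat{\Z}(1) \cong \widehat{\Z}$ so that the flat bundle associated to $g^a$ is $(\mc{O}, d+ a\, dg/g)$. This also normalizes generators of inertia groups on curves. The \textit{exponents} of a local system at a puncture are the $r \bmod \Z$ such that $\ee(r)$ is an eigenvalue of this generator.

Our parameters are the points of the compact torus
\[
\bbT= \Big\{ (\beta, (a_s)_{s \in S}) \in (\RR/\Z)^{1+n} : \sum_{s \in S} a_s=0, \text{ and } a_s= -k \beta \text{ for } s \in \Delta \Big\}.
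\]
Its character group $\bbX$ is free on $\beta$ and the $a_s$ with $s \notin \Delta \cup \{1\}$. Let $\Lambda$ be the completed group ring of $\bbX \otimes \Z_\ell$ over $\Z_\ell[\mu_n] \subset \Qlb$, and write $[\xi] \in \Lambda^\times$ for the element attached to $\xi \in \bbX$. Thus $\Lambda$ is a power series ring in the variables $[\xi]-1$, as $\xi$ runs over our basis. We write $g^\xi$ for the rank one $\Lambda$-local system $\gamma \mapsto [\xi]^{\kappa_g(\gamma)}$.

We call $\tau \in \bbT$ \textit{admissible} if it has $\ell$-power order and $\beta(\tau) \neq 0$. Such a point defines a homomorphism $\Lambda \to \Qlb$, $[\xi] \mapsto \ee(\xi(\tau))$, under which $g^\xi$ specializes to $g^{\xi(\tau)}$. We indicate this specialization by a subscript $\tau$.

\begin{lemma}\label{dense}
Let $\Omega \subset \bbT$ be open and non-empty, and let $f \in \Lambda$ be non-zero. Then $f_\tau \neq 0$ for some admissible $\tau \in \Omega$.
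\end{lemma}
\proof
Multiplying $f$ by $[\beta]-1$, we may ignore the condition $\beta(\tau) \neq 0$. The set $\Omega$ contains a product of intervals, and hence a product of infinite sets of points of $\ell$-power order. By Weierstrass preparation, a non-zero power series in one variable over the integers of a finite extension of $\Q_\ell$ has finitely many zeros in the open unit disc. The lemma follows by induction on the number of variables.
\endproof

Next we recall a hypergeometric local system. Over the line $u \neq 0, 1, \infty$, let $W$ be the family of curves $z \neq 0, 1, u, \infty$, with projection $\mathrm{pr}$, and set
\[
\varphi(u, z)= \frac{(z-1)(z-u)}{z(1-u)}, \qquad \mc{G}= R^1 \mathrm{pr}_* \big(z^{1/n} \otimes \varphi^\beta \big).
\]

\begin{lemma}\label{hyper}
The sheaf $\mc{G}$ is a local system of free $\Lambda$-modules of rank two, and its formation commutes with specialization of the coefficients. The characteristic polynomials of its local monodromies at $u=0, 1, \infty$ have roots
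\[
\{\ee(1/n), 1\}, \qquad \{[\beta], [\beta]^{-1}\}, \qquad \{\ee(-1/n), 1\}.
\]
The pullback $\mc{F}$ of $\mc{G}$ along $u=x^n$ extends from $U^\circ$ to a local system on $U$.
\end{lemma}
\proof
The fibres of $W$ are affine curves of Euler characteristic $-2$, and the monodromy of $z^{1/n} \otimes \varphi^\beta$ around $z=0$ is non-trivial modulo the maximal ideal of $\Lambda$. So there is cohomology only in degree one, for any quotient of $\Lambda$, and the first claim follows. For admissible $\tau$, the periods of $\mc{G}_\tau$ are Euler integrals
\[
(1-u)^{-\beta} \int z^{1/n- \beta}(z-1)^\beta (z-u)^\beta \, dz.
\]
Their exponents at $0, 1, \infty$ are classically known to be $\{1/n, 0\}$, $\{\beta, -\beta\}$, $\{-1/n, 0\}$ modulo $\Z$. By Lemma \ref{dense}, this determines the characteristic polynomials over $\Lambda$. The local monodromies at $0$ and $\infty$ therefore have order $n$, which gives the last claim.
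\endproof

The local system that interests us is
\[
\mc{V}= \Sym^k \mc{F} \otimes \bigotimes_{s \in S} (x-s)^{a_s}.
\]
It has rank $w$, and it extends to $U$ because $\sum a_s=0$. For admissible $\tau$, and $j \colon U \to \bbP^1$ the inclusion, we put
\[
H_\tau= H^1(\bbP^1_{\Qb}, j_* \mc{V}_\tau).
\]

\begin{prop}\label{motive}
Let $\tau$ be admissible, let $N$ be $n$ times its order, and let $F= \Q(\mu_N)$. There is a motive $M_\tau$ of weight $w$ over $F$, with coefficients in $F$, whose $\Qlb$-realization restricted to $\Gamma$ is $H_\tau$. Its $\lambda$-adic realizations form an $F$-rational compatible system. If $\sigma$ raises roots of unity to the power $m \equiv 1 \pmod{n \ell}$, then $h(M_\tau, \sigma)= h(M_{m \tau}, 1)$.
\end{prop}
\proof
Choose rational representatives for the coordinates of $\tau$. Let $X$ be the \'etale cyclic cover
\[
y^N= \prod_{s \in S} (x-s)^{N a_s} \prod_{i=1}^k z_i^{N/n} \varphi(x^n, z_i)^{N \beta}
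\]
of the variety of $(x, z_1, \ldots, z_k)$ with $x \in U^\circ$ and $(x^n, z_i) \in W$. It is smooth of dimension $w$ over $F$, and $\mu_N \times S_k$ acts on it. By the K\"unneth formula and the Leray spectral sequence, $H^1(U^\circ_{\Qb}, \mc{V}_\tau)$ is the part of $H^w(X_{\Qb})$ on which $\mu_N$ acts by the appropriate faithful character and $S_k$ acts by the sign.

The four exponents $\pm 1/n- \beta, \beta, \beta$ on a fibre of $W$ are non-integral, so $\mc{G}_\tau$ is an eigenspace in the $H^1$ of a family of smooth projective curves. Hence $\mc{V}_\tau$ is pure of weight $k$. Its local monodromies have finite order, and $H_\tau$ is the weight $w$ part of $H^1(U^\circ_{\Qb}, \mc{V}_\tau)$. Now the weight $w$ part of $H^w(X)$ is the quotient of $H^w(\overline{X})$ by the Gysin images of the boundary components, for an equivariant normal crossings compactification $\overline{X}$. It is therefore a motive, and we let $M_\tau$ be its isotypic part.

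At primes not dividing $N$, the curves involved have good reduction and the local systems are tame. By the trace formula, the Frobenius traces on $H^1_c(U^\circ, \mc{V}_\tau)$, minus those on $H^2_c$, are character sums in $F$ independent of $\lambda$. The part of weight $w$ in this virtual representation is $H_\tau$, which proves compatibility. Finally, changing the embedding of the coefficients by $\sigma$ multiplies all the exponents by $m$, and this fixes $1/n$ modulo $\Z$.
\endproof

\section{Forcing large monodromy}
In this section we show that every open subset of $\bbT$ contains points $\tau$ for which the Galois action on $H_\tau$ is large.

\subsection{Axiomatics}
We first reduce the problem to a calculation at the origin of $\Lambda$. We use the rational base point $\infty \in U$, so that $\pi_1(U_{\Qab})= \pi \rtimes \Gamma$ with $\pi= \pi_1(U_{\Qb})$. The profinite group $\pi$ is generated by inertia generators $\gamma_s$, for $s \in S$, with the single relation that their product in a suitable order is $1$. We also write $\mc{V}$ for the stalk at $\infty$.

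The continuous cocycles $Z^1(\pi, \mc{V})$ form a finite free $\Lambda$-module with a linear action of $\Gamma$. For a $\Lambda$-algebra $A$, let $P_A$ be the module of those $\psi \in Z^1(\pi, \mc{V}) \otimes A$ such that $\psi(\gamma_s) \in (\gamma_s-1)(\mc{V} \otimes A)$ for all $s$, modulo coboundaries. When $A= \Qlb$ via an admissible $\tau$, this parabolic cohomology group is $H_\tau$. Since $P_A$ is built from finitely many kernels and images of matrices over $\Lambda$, generic freeness gives a non-zero $f \in \Lambda$ such that $P_{\Lambda[1/f]}$ is free, and its formation commutes with base change to any field over $\Lambda[1/f]$.

By a \textit{tangent vector} we mean a homomorphism $\bbX \to \Qlb$, written $\xi \mapsto \dot{\xi}$. In other words, it is a tuple $(\dot\beta, (\dot a_s))$ satisfying the linear relations that define $\bbT$. It gives a homomorphism
\[
\Lambda \to R= \Qlb[[t]], \qquad [\xi] \mapsto \exp(t \dot\xi).
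\]
The image of $f$ is non-zero for a general tangent vector, as one sees from the homogeneous part of $f$ of lowest degree.

\begin{hypothesis}\label{hyp}
There are a tangent vector for which $f$ has non-zero image in $R$, and a $\Gamma$-stable $R$-lattice $E_R \subset P_{\Frac R}$ of rank $d$, with reduction $E= E_R/tE_R$, such that
\begin{itemize}
\item each $\sigma \in \Gamma$ acts on $E_R$ as $1+ t D_\sigma$ modulo $t^2$, for some $D_\sigma \in \End(E)$;
\item the operators $\ad(D_\sigma)$ have no common invariant subspace in $\mf{sl}(E)$ other than $0$ and $\mf{sl}(E)$.
\end{itemize}
\end{hypothesis}

\begin{prop}\label{formal}
Assume Hypothesis \ref{hyp}. Let $\Omega \subset \bbT$ be a non-empty open set such that $h(M_\tau, 1)$ has at least two non-zero entries for all admissible $\tau \in \Omega$. Then for some admissible $\tau \in \Omega$, the motive $M_\tau$ has rank $d$ and full monodromy.
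\end{prop}
\proof
The endomorphisms $(\Ad(\sigma)-1)/t$ of $\mf{sl}(E_R)$ reduce to the $\ad(D_\sigma)$. By Burnside's theorem and Nakayama's lemma, they generate the $R$-algebra $\End_R(\mf{sl}(E_R))$. Hence there are $(d^2-1)^2$ elements of $\Gamma$ whose images form a basis of $\End(\mf{sl}(P_{\Frac R}))$. This says that a certain determinant $f' \in \Lambda[1/f]$ has non-zero image in $\Frac R$, so $f' \neq 0$. By Lemma \ref{dense}, there is an admissible $\tau \in \Omega$ at which neither $f$ nor $f'$ vanishes. Then $H_\tau$ has dimension $d$, and $\Gamma$ acts irreducibly on $\mf{sl}(H_\tau)$.

Let $G \subset \GL(H_\tau)$ be the Zariski closure of the image of $\Gal(\Qb/F)$. The image of its Lie algebra in $\mf{pgl}(H_\tau) \cong \mf{sl}(H_\tau)$ is $\Gamma$-stable. It is non-zero, because the Lie algebra contains, after extension of scalars, the Hodge--Tate operators (\cite{sen}), and one of these is non-scalar by assumption. So $G$ contains $\SL_d$.

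For the other primes we use a theorem of Hui (\cite[Theorem 3.19, Remark 3.22]{hui}): in an $F$-rational compatible system of semisimple representations of the Galois group of a number field, the semisimple rank of the algebraic monodromy group is independent of $\lambda$. The only connected semisimple subgroup of $\GL_d$ of rank $d-1$ is $\SL_d$. Thus every $M_{\tau, \lambda}$ is irreducible, with monodromy group containing $\SL_d$. The determinant has non-zero weight, so the group is $\GL_d$.
\endproof

\subsection{The Galois action to first order}
We now verify Hypothesis \ref{hyp}. We take the tangent vector to be very general, that is, outside a countable union of hypersurfaces; this is possible because $\Qlb$ is uncountable. Let $\rho$ be the representation of $\pi \rtimes \Gamma$ on $\mc{V} \otimes R$. Let $V= \Sym^k(\Qlb^2)$, let $X_+$ and $X_-$ be the standard raising and lowering operators of $\mf{sl}_2$, and for $s \in S$ set
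\[
Y_s= s X_+ + s^{-1} X_-, \qquad A_s= \dot a_s+ \dot\beta Y_s \in \End(V), \qquad V_s= A_s V.
\]
The eigenvalues of $Y_s$ on $V$ are $k, k-2, \ldots, -k$. So $A_s$ is invertible for $s \notin \Delta$, and $V_s$ is a hyperplane for $s \in \Delta$. Note also that $Y_{-s}= -Y_s$ and $\sum_s A_s=0$.

\begin{lemma}\label{residues}
The representation $\rho$ is trivial modulo $t$. We can identify $\mc{V} \otimes R$ with $V \otimes R$ so that $\rho(\gamma_s) \equiv 1+ t A_s \pmod{t^2}$ for all $s \in S$.
\end{lemma}
\proof
Modulo $t$, the sheaf $\mc{G}$ has fibres $H^1(\mathbb{G}_m \setminus \{1, u\}, z^{1/n})$. Since $z^{1/n}$ has no cohomology on $\mathbb{G}_m$, the residues at $z=1$ and $z=u$ identify this sheaf, over $\Qab$, with $1 \oplus u^{1/n}$. Its pullback along $u=x^n$ is trivial, which proves the first claim.

Let $g_0, g_1, g_\infty$ be the local monodromies of $\mc{G} \otimes R$, with $g_0 g_1 g_\infty=1$. Choose a basis in which $g_0= \mathrm{diag}(\zeta, 1)$, where $\zeta= \ee(1/n)$, and write $g_1 \equiv 1+ tY \pmod{t^2}$. The eigenvalues of $g_1$ are $\exp(\pm t \dot\beta)$, so $\tr Y=0$ and $\det Y= -\dot\beta^2$. Also $\tr(g_0 g_1)= \tr(g_\infty^{-1})= \zeta+1$, so $\tr(g_0 Y)=0$. The diagonal entries of $Y$ therefore vanish, and after rescaling the basis we have $Y= \dot\beta(X_+ + X_-)$.

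The local monodromies of $\mc{F}$ at the successive points of $S$ are conjugate under $\pi$ to the elements $g_0^i g_1 g_0^{-i}$, whose first order terms are $\dot\beta(\zeta^i X_+ + \zeta^{-i} X_-)$. Conjugation by $\pi$ does not affect first order terms. After rescaling and possibly exchanging the two basis vectors, the first order term at $s$ is thus $\dot\beta Y_s$. Taking $\Sym^k$ and twisting gives the lemma.
\endproof

Define
\[
Z= \Big\{ (v_s) \in \bigoplus_{s \in S} V_s : \sum_s v_s=0 \Big\}, \qquad B= \{(A_s v)_s : v \in V\}, \qquad E= Z/B.
\]
Then $\dim E= d$. For a function $c \colon S \setminus \{1\} \to \Qlb$, define an operator $D_c$ on $V^S$ by
\begin{equation}\label{Dc}
(D_c v)_s= \sum_{s' \neq s} c(s'/s) \, (A_{s'} v_s- A_s v_{s'}).
\end{equation}
For $\sigma \in \Gamma$, let $c_\sigma(\zeta) \in \Z_\ell$ be the $\ell$-component of $\kappa_{1- \zeta}(\sigma)$. Roots of unity have trivial Kummer character over $\Qab$, so $c_\sigma(\zeta)= c_\sigma(\zeta^{-1})$.

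\begin{prop}\label{firstorder}
There is a $\Gamma$-stable lattice $E_R \subset P_{\Frac R}$ with reduction $E$, on which each $\sigma \in \Gamma$ acts as $1+ tD_\sigma$ modulo $t^2$, where $D_\sigma- D_{c_\sigma}$ is a scalar. In particular, $D_{c_\sigma}$ preserves $Z$ and $B$.
\end{prop}
\proof
Write $\rho(\gamma_s)= 1+ t \widetilde{A}_s$. For $s \in \Delta$, the relation $a_s= -k \beta$ shows that $\rho(\gamma_s)$ has the eigenvalue $1$. So for every $s$, the matrix $\widetilde{A}_s$ has the same rank as its reduction $A_s$, and its image $\widetilde{V}_s$ is a direct summand of $V \otimes R$ lifting $V_s$.

Let $Z_R$ be the module of cocycles $\psi$ with $\psi(\gamma_s) \in \widetilde{V}_s$ for all $s$. It is the kernel of the map $\bigoplus \widetilde{V}_s \to V \otimes R$ given by the relation among the $\gamma_s$. Modulo $t$ this map is the sum, which is surjective. So $Z_R$ is a direct summand of $(V \otimes R)^S$ lifting $Z$. Likewise $B_R= \{(\widetilde{A}_s v)_s\}$ is a direct summand lifting $B$. These two modules are the integral points of the spaces of parabolic cocycles and of coboundaries over $\Frac R$, so they are $\Gamma$-stable. We take $E_R= Z_R/B_R$.

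Fix $\sigma \in \Gamma$, and write $c= c_\sigma$. For each $s$, choose an element $\sigma_s$ above $\sigma$ in the decomposition group containing $\gamma_s$. It commutes with $\gamma_s$, since $\sigma$ fixes all roots of unity. So $\alpha_s= \sigma^{-1} \sigma_s \in \pi$ satisfies
\[
\sigma^{-1} \gamma_s \sigma= \alpha_s \gamma_s \alpha_s^{-1}.
\]
To find the class of $\alpha_s$ in $\pi^{\mathrm{ab}}$, consider $g=(x-s')/(x-s'')$ for $s', s'' \in S \setminus \{s\}$. We have $\kappa_g(\sigma)=0$, because $g(\infty)=1$, and $\kappa_g(\sigma_s)= \kappa_{g(s)}(\sigma)$. The $\ell$-component of $\kappa_g(\alpha_s)$ is therefore $c(s'/s)- c(s''/s)$. These values determine the class of $\alpha_s$ up to a multiple of $\gamma_s$. After multiplying $\sigma_s$ by a power of $\gamma_s$, we thus have
\[
\alpha_s= \sum_{s' \neq s} c(s'/s) \, \gamma_{s'} \quad \text{in } \pi^{\mathrm{ab}} \otimes \Z_\ell.
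\]
Consequently $\rho(\alpha_s) \equiv 1+ tG_s \pmod{t^2}$, where $G_s= \sum_{s' \neq s} c(s'/s) A_{s'}$. Since $c(\zeta)= c(\zeta^{-1})$,
\begin{equation}\label{Gs}
G_s= \sum_{s' \neq s} c(s'/s) \dot a_{s'}+ \dot\beta \Big( \sum_{\zeta \neq 1} c(\zeta) \zeta \Big) Y_s,
\end{equation}
so $G_s$ commutes with $A_s$. Write $\rho(\sigma) \equiv 1+ tC \pmod{t^2}$. As $\rho(\sigma \alpha_s)$ commutes with $\rho(\gamma_s)$, the operator $C+G_s$ commutes with $A_s$. Hence $C$ commutes with every $Y_s$, and it is a scalar.

Finally, for $\psi \in Z_R$ with values $v_s= \psi(\gamma_s)$, the cocycle relation gives
\begin{align*}
(\sigma \psi)(\gamma_s) &= \rho(\sigma) \left( \rho(\alpha_s) v_s+ \big(1- \rho(\alpha_s \gamma_s \alpha_s^{-1})\big) \psi(\alpha_s) \right) \\
&\equiv v_s+ t \Big( Cv_s+ G_s v_s- A_s \sum_{s' \neq s} c(s'/s) v_{s'} \Big) \pmod{t^2}.
\end{align*}
Here we have used that $\psi$ is a homomorphism modulo $t$. This is the desired formula.
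\endproof

Let $\mc{C}$ be the $\Qlb$-span of the functions $c_\sigma$. For $c \in \mc{C}$ and $\zeta \in \mu_p \setminus \{1\}$, put $c^-(\zeta)= c(\zeta)- c(-\zeta)$. The following lemma is the only arithmetic input that we need.

\begin{lemma}\label{units}
The space $\mc{C}$ contains the indicator function of $\{-1\}$. Every function on $\mu_p \setminus \{1\}$ that is invariant under inversion has the form $c^-$ for some $c \in \mc{C}$.
\end{lemma}
\proof
The numbers $2$ and $1- \omega^i$, for $1 \leq i \leq (p-1)/2$, are multiplicatively independent. This follows from the independence of the cyclotomic units (\cite[\S 8.1]{washington}), after taking valuations at $2$ and $p$. Their Kummer classes in $H^1(\Q(\mu_p), \Q_\ell(1))$ are therefore linearly independent. They remain so over $\Qab$, since $H^1(\Gal(\Qab/\Q(\mu_p)), \Q_\ell(1))=0$: the group is abelian and acts by a non-trivial character. So the values of $c \in \mc{C}$ at $-1$ and at these $\omega^i$ can be prescribed arbitrarily.

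The identity $(1+ \zeta)(1- \zeta)= 1- \zeta^2$ gives $c(-\zeta)= c(\zeta^2)- c(\zeta)$ for $\zeta \in \mu_p \setminus \{1\}$, and the first claim follows. It also gives $c^-(\zeta)= 2c(\zeta)- c(\zeta^2)$. The second claim follows because $2$ is not an eigenvalue of a permutation matrix.
\endproof

\subsection{The Lie algebra generated by the derivatives}
Let $\mf{h} \subset \End(E)$ be the smallest algebraic Lie algebra containing the operators $D_c$, for $c \in \mc{C}$.

\begin{prop}\label{lie}
For a very general tangent vector, $\mf{h}$ contains $\mf{sl}(E)$.
\end{prop}
\proof
In this proof, $x$ and $y$ denote elements of $\mu_p$. We call $x$ \textit{free} if $-x \notin \Delta$. Thus $1, \omega, \omega^2, \omega^3$ are free.

\textit{Step 1: a torus.} The operator $A_x+ A_{-x}$ is the scalar $\nu_x= \dot a_x+ \dot a_{-x}$. The only $\Q$-linear relations among the $\nu_x$ are the multiples of $\sum \nu_x=0$; in particular $\nu_x \neq 0$. Since $V_x=V$, we can write $V_x \oplus V_{-x}= K_x \oplus Q_x$, where
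\[
K_x= \{(v, -v) : v \in V_{-x}\}, \qquad Q_x= \{(A_x v, A_{-x} v) : v \in V\}.
\]
We identify $K_x$ with $V_{-x}$ by the first coordinate. The sum $K= \bigoplus K_x$ lies in $Z$, and $B$ lies in $\bigoplus Q_x$. Hence
\[
E= K \oplus Q, \qquad Q= \Big(Z \cap \bigoplus Q_x \Big)/B.
\]
If $c$ is the indicator function of $\{-1\}$, then (\ref{Dc}) shows that $D_c$ acts by $\nu_x$ on $K_x$ and by $0$ on $Q$. Because $\mf{h}$ is algebraic, it contains every operator that acts by $0$ on $Q$ and by scalars $t_x$ on the $K_x$, with $\sum t_x=0$. For $x \neq y$, the weight space of this torus in $\End(E)$ with weight $t_x- t_y$ is exactly $\Hom(K_y, K_x)$; here we use $p \geq 5$. So $\mf{h}$ contains the $\Hom(K_y, K_x)$-component of each of its elements.

\textit{Step 2: $\mf{h}$ contains $\mf{sl}(K)$.} Let $x \neq y$. By (\ref{Dc}), the image under $D_c$ of $(v, -v) \in K_y$ has component
\begin{equation}\label{block}
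c^-(y/x) \cdot (-A_x v, \, A_{-x} v)
\end{equation}
in $V_x \oplus V_{-x}$. Its component in $K_x$ is $-2 \nu_x^{-1} c^-(y/x) \, T_x v$, where $T_x= A_x A_{-x}$. By Lemma \ref{units} and Step 1, $\mf{h}$ therefore contains the map $T_x \colon K_y \to K_x$, extended by zero.

If $x$ is free, then $T_x=(\dot a_x+ \dot\beta Y_x)(\dot a_{-x}- \dot\beta Y_x)$ is invertible with distinct eigenvalues, so $Y_x$ is a polynomial in $T_x$. For $x \neq y$, the operators $Y_x$ and $Y_y$ have the same span as $X_+$ and $X_-$. So if $x \neq y$ are both free, $T_x$ and $T_y$ generate the algebra $\End(V)$.

Now let $x_1, \ldots, x_4$ be distinct free elements. For $i=2,3,4$, let $J_i= \mf{h} \cap \Hom(K_{x_i}, K_{x_1})$, regarded as a subspace of $\End(V)$. Taking brackets with the maps just found shows that $J_i T_{x_i} \subset J_{i'}$ whenever $i' \neq i$. The $T_{x_i}$ are invertible, so the three spaces have the same dimension and these inclusions are equalities. Thus $J_3= J_2 T_{x_2}= J_4$ and $J_2= J_3 T_{x_3}= J_4$. This common subspace is a right ideal of $\End(V)$, and it contains the invertible element $T_{x_1}$. We conclude that $\mf{h}$ contains $\Hom(K_y, K_x)$ for any two distinct free elements $x$ and $y$.

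If $x'$ is not free, then $T_{x'} \colon K_x \to K_{x'}$ is surjective and $T_x \colon K_{x'} \to K_x$ is injective. Taking brackets with $\Hom(K_y, K_x)$ and $\Hom(K_x, K_y)$ respectively, we find that $\mf{h}$ contains $\Hom(K_y, K_{x'})$ and $\Hom(K_{x'}, K_y)$. Together these spaces generate $\mf{sl}(K)$.

\textit{Step 3: the $Q$-components of the spaces $D_c(K)$ span $Q$.} Taking $u_x= v_x+ v_{-x}$ identifies $Z/K$ with the space of $(u_x) \in V^{\mu_p}$ such that $\sum u_x=0$. It suffices to show that the $D_c(K_y)$, for $y=1, \omega, \omega^2$, span this space. By (\ref{block}), the image of $v \in K_y=V$ is determined by
\[
u_x= c^-(y/x)(A_{-x}- A_x) v \qquad (x \neq y).
\]
That these vectors span is a Zariski-open condition on the tangent vector, so we may check it at any one tangent vector. We take $\dot\beta=0$, all $\dot a_{-x}=0$, $\dot a_1= 1-p$, and $\dot a_x=1$ for $x \neq 1$.

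Identify $\mu_p$ with $\Z/p$ using $\omega$, and let $e_i$ be the standard basis of $\Qlb^{\Z/p}$. By Lemma \ref{units}, we can take $c^-$ to be the indicator function of $\{\pm r\}$. The span then contains
\[
(e_{i+r}+ e_{i-r}- 2e_i) \otimes V \qquad \text{for } i \in \{0,1,2\} \text{ and } i \pm r \neq 0.
\]
So we must show that a function $\phi \colon \Z/p \to \Qlb$ with $\phi(0)=0$, which satisfies $\phi(i+r)+ \phi(i-r)= 2 \phi(i)$ for these $i$ and $r$, is zero. The case $i=0$ says that $\phi$ is odd. The case $i=1$ then says that
\[
\phi(m+2)= \phi(m)+ 2 \phi(1) \qquad \text{for } m \neq 0, -2.
\]
Taking $m=2, 4$ gives $\phi(6)= \phi(2)+ 4 \phi(1)$, while the case $i=2$, $r=4$ gives $\phi(6)= 3 \phi(2)$. So $\phi(2)= 2 \phi(1)$, and the displayed relation holds for all $m$. Summing over $m$ gives $\phi(1)=0$, and hence $\phi=0$.

\textit{Step 4: duality.} The operators $X_\pm$ are self-adjoint for the symmetric form on $\Qlb^2$ with matrix $\left( \begin{smallmatrix} 0 & 1 \\ 1 & 0 \end{smallmatrix} \right)$. This form induces a non-degenerate symmetric form $(\, , \,)$ on $V$, for which all the $A_s$ are self-adjoint. The rule $\langle A_s v, A_s v' \rangle= (A_s v, v')$ defines a non-degenerate symmetric form on $V_s$. For the sum of these forms we have $B^\perp= Z$, so $E$ inherits a non-degenerate form.

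Each $D_c$ is self-adjoint. Indeed, the terms $G_s v_s$ in (\ref{Dc}) are self-adjoint by (\ref{Gs}), and the remaining terms contribute the symmetric expression $-\sum_{s \neq s'} c(s'/s)(v_{s'}, v'_s)$ to $\langle D_c v, v' \rangle$. By the description of $K$ and $Q$ as sums of eigenspaces in Step 1, they are orthogonal. So the $\Hom(Q,K)$-component of $D_c$ is adjoint to its $\Hom(K,Q)$-component. By Step 3, the $\Hom(Q,K)$-components of the $D_c$ have no common kernel.

\textit{Step 5.} By Step 2, $\mf{h}$ is an $\mf{sl}(K)$-submodule of $\End(E)$. Since $\dim K \geq 3$, the spaces $\Hom(K,Q)$ and $\Hom(Q,K)$ are isotypic components of $\End(E)$. So the projections of $\mf{h}$ to them are contained in $\mf{h}$, and have the form $\Hom(K, Q')$ and $\Hom(Q/Q'', K)$ for subspaces $Q', Q'' \subset Q$. Steps 3 and 4 show that $Q'=Q$ and $Q''=0$. Finally, $\Hom(K,Q)$ and $\Hom(Q,K)$ generate $\mf{sl}(E)$.
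\endproof

The stabilizer in $\End(E)$ of a subspace of $\mf{sl}(E)$ is an algebraic Lie algebra. So a subspace stable under all $\ad(D_\sigma)$ is stable under $\mf{h}$, and by Proposition \ref{lie} it is $0$ or $\mf{sl}(E)$. Together with Proposition \ref{firstorder}, this verifies Hypothesis \ref{hyp}. Proposition \ref{formal} now gives the main result of this section:

\begin{thm}\label{big}
Let $\Omega \subset \bbT$ be a non-empty open set such that $h(M_\tau, 1)$ has at least two non-zero entries for all admissible $\tau \in \Omega$. Then for some admissible $\tau \in \Omega$, the motive $M_\tau$ has full monodromy.
\end{thm}

\section{Some Hodge numbers}\label{hodge}
In this section we work over $\CC$. We consider admissible points $\tau$ of the form
\begin{equation}\label{coords}
\beta= \frac{1- \varepsilon}{2}, \qquad a_s= -k \beta- b_s, \qquad \text{with } 0< \varepsilon< \min\Big(\frac{1}{p}, \frac{1}{k}\Big) \text{ and } 0 \leq b_s<1.
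\end{equation}
In these coordinates, the relations defining $\bbT$ say that $b_s=0$ for $s \in \Delta$, and that
\[
b= \sum_{s \in S} b_s- pk \varepsilon
\]
is an integer.

The local monodromies of $\mc{G}_\tau$ and $\mc{V}_\tau$ have finite order. So on a suitable finite Galois cover $C \to \bbP^1$, with group $G$, each extends to a polarized complex variation of Hodge structure on the compact curve $C$. If $\mc{L}$ is a $G$-equivariant line bundle on $C$, we call $D= \deg(\mc{L})/|G|$ its \textit{normalized degree}. Its \textit{exponent} $r_y \in \Q/\Z$ at $y \in \bbP^1$ is the order of vanishing of a non-zero invariant local section at a point above $y$, divided by the ramification index. Both are additive in tensor products, and the exponents of the graded pieces of a variation of Hodge structure are the exponents of the underlying local system. Write $\{r\} \in [0,1)$ for the fractional part, and $\chi$ for the Euler characteristic of the $G$-invariant part of cohomology. The invariant sections of $\mc{L}$ form a line bundle on $\bbP^1$ of degree $D- \sum \{r_y\}$. By this and Serre duality,
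\begin{equation}\label{rr}
\chi(\mc{L})= 1+ D- \sum_y \{r_y\}, \qquad \chi(\mc{L} \otimes \Omega^1_C)= -1+ D+ \sum_y \{-r_y\}.
\end{equation}

\subsection{Rank two}
The next lemma is a form of Schwarz's theorem: the period map of $\mc{G}_\tau$ sends the upper half plane onto a hyperbolic triangle with angles $\pi/n$, $\pi \varepsilon$, $\pi/n$.

\begin{lemma}\label{schwarz}
The graded pieces $\Gr^1 \mc{F}_\tau$ and $\Gr^0 \mc{F}_\tau$ are line bundles. Their normalized degrees are $\alpha/2$ and $-\alpha/2$, where $\alpha= n-2- n \varepsilon$. At each $s \in S$ their exponents are $\beta$ and $\beta+ \varepsilon$ respectively.
\end{lemma}
\proof
On a fibre of $W$, the fractional parts of the four exponents are $\beta$, $\beta$, and $1- \beta \pm 1/n$. They sum to $2$, so $\mc{G}_\tau$ has Hodge numbers $(1,1)$ by the Chevalley--Weil formula (see \cite[\S 2]{dm}). No sum of one exponent of $\mc{G}_\tau$ from each of $0, 1, \infty$ is an integer, so $\mc{G}_\tau$ is irreducible. Hence the Kodaira--Spencer map $\theta \colon \Gr^1 \to \Gr^0 \otimes \Omega^1_C$ is non-zero, and the normalized degree $D$ of $\Gr^1 \mc{G}_\tau$ is positive. The normalized degree of $\Gr^0 \mc{G}_\tau$ is $-D$.

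For a point $y$ of the $u$-line, let $\vartheta_y=(m_y+1)/e_y$, where $e_y$ is the ramification index and $m_y$ is the order of vanishing of $\theta$ above $y$. Counting the zeros of $\theta$ with the Riemann--Hurwitz formula gives
\[
2D= -2+ \sum_y (1- \vartheta_y).
\]
Since $\theta$ is $G$-invariant, $\vartheta_y$ is congruent modulo $\Z$ to the exponent of $\Gr^0$ at $y$ minus that of $\Gr^1$. So $\vartheta_0, \vartheta_\infty \equiv \pm 1/n$ and $\vartheta_1 \equiv \pm \varepsilon$, and the other $\vartheta_y$ are positive integers.

From $D>0$ we see that the other $\vartheta_y$ equal $1$, and that $\vartheta_0+ \vartheta_1+ \vartheta_\infty<1$. As $\varepsilon< 2/n$, this forces $\vartheta_0= \vartheta_\infty= 1/n$ and $\vartheta_1= \varepsilon$. Thus $2D= 1- 2/n- \varepsilon$. At $u=1$, the exponent of $\Gr^1$ must be $\beta$ and that of $\Gr^0$ must be $-\beta \equiv \beta+ \varepsilon$. Pulling back along $u=x^n$ gives the lemma.
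\endproof

\subsection{The twisted symmetric power}
\begin{prop}\label{hodgenumbers}
Let $\tau$ be as in (\ref{coords}), and suppose that the number $m$ of $s \in S$ with $b_s> k \varepsilon$ is non-zero. Then the entries of $h(M_\tau, 1)$ are
\begin{align*}
h_0 &= k(p-1)+ m- b- 1, \\
h_q &= \# \{ s \in S : (k-q) \varepsilon< b_s< (k-q+1) \varepsilon \} \qquad (0<q<w), \\
h_w &= k(p-1)+ b- 1.
\end{align*}
\end{prop}
\proof
By Lemma \ref{schwarz}, for $0 \leq q \leq k$ the graded piece $\mc{L}_q= \Gr^q \mc{V}_\tau$ is a line bundle of normalized degree $(2q-k) \alpha/2$. Its exponent at $s \in S$ is
\[
r_{s,q}= (k-q) \varepsilon- b_s,
\]
and its other exponents vanish. Put $\mc{L}_{-1}= \mc{L}_w=0$.

We have $H^i(\bbP^1, j_* \mc{V}_\tau)= H^i(C, \mc{V}_\tau)^G$. By Deligne's theorem (\cite[\S 2]{zucker}), $\Gr^q H^i(C, \mc{V}_\tau)$ is the degree $i$ hypercohomology of the complex $\mc{L}_q \to \mc{L}_{q-1} \otimes \Omega^1_C$. This Hodge filtration agrees with the one coming from $H^w(X)$, since the Leray spectral sequence is compatible with mixed Hodge structures (\cite{saito}). At a point with $b_s> k \varepsilon$, none of the $r_{s,q}$ is an integer, so the cohomology vanishes for $i=0$ and $i=2$. Therefore
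\[
h_q= \chi(\mc{L}_{q-1} \otimes \Omega^1_C)- \chi(\mc{L}_q).
\]
For $0<q<w$, formula (\ref{rr}) gives
\[
h_q= -2- \alpha+ \sum_s \big( \{r_{s,q}\}+ \{-r_{s,q}- \varepsilon\} \big)= \sum_s \big( \{r_{s,q}\}+ \{-r_{s,q}- \varepsilon\}+ \varepsilon- 1 \big).
\]
The last summand is $1$ if the open interval $(r_{s,q}, r_{s,q}+ \varepsilon)$ contains an integer, and $0$ otherwise. This interval lies in $(-1,1)$, so we obtain the stated formula. For the outer entries, (\ref{rr}) gives
\[
h_w= \frac{k \alpha}{2}- 1+ \sum_s b_s, \qquad h_0= \frac{k \alpha}{2}- 1+ \sum_s \{k \varepsilon- b_s\}= \frac{k \alpha}{2}- 1+ nk \varepsilon+ m- \sum_s b_s.
\]
It remains to substitute $k \alpha/2= k(p-1)- pk \varepsilon$ and $\sum b_s= b+ pk \varepsilon$.
\endproof

\section{Application to prescribed Hodge numbers}
We now combine the results of the last two sections. At no extra cost, we can make a single motive realize all of the vectors that the construction allows in a given rank.

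\begin{thm}\label{main}
Let $w \geq 2$, let $p \geq 5$ be prime, and let $d= 2w(p-1)- \delta$ with $0 \leq \delta \leq p-4$. There are a field $F= \Q(\mu_{2p \cdot 3^r})$ and a motive $M$ over $F$, with coefficients in $F$, of rank $d$ and weight $w$, such that:
\begin{enumerate}
\item $M$ has full monodromy;
\item every vector $(h_0, \ldots, h_w)$ of non-negative integers with sum $d$ and
\[
\min(h_0, h_w) \geq (w-1)(p-1)
\]
is equal to $h(M, \sigma)$ for some embedding $\sigma$.
\end{enumerate}
\end{thm}
\proof
Choose $\Delta$ of cardinality $\delta$. Let $h$ be a vector as in (2), and put
\[
b= h_w- k(p-1)+ 1, \qquad m= h_0+ h_w- 2k(p-1)+ 2.
\]
Then $0<b<m$, and $m+ h_1+ \cdots+ h_{w-1}= n- \delta$. So we can partition $S \setminus \Delta$ into sets $S_1, \ldots, S_{w-1}$ of sizes $h_1, \ldots, h_{w-1}$ and a set $S'$ of size $m$. Let $\Omega_h \subset \bbT$ be the set of all points of the form (\ref{coords}), admissible or not, such that
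\begin{itemize}
\item $(k-q) \varepsilon< b_s< (k-q+1) \varepsilon$ for $s \in S_q$;
\item $k \varepsilon< b_s<1$ for $s \in S'$;
\item $\sum_s b_s- pk \varepsilon= b$.
\end{itemize}
This set is open, because the left side of the last condition is an integer that varies continuously. To see that it is non-empty, choose a small $\varepsilon$ and any $b_s$ satisfying the first condition. Give the $b_s$, for $s \in S'$, the common value required by the third. This value tends to $b/m \in (0,1)$ as $\varepsilon \to 0$, so the second condition holds for small $\varepsilon$. By Proposition \ref{hodgenumbers}, $h(M_\tau, 1)=h$ for every admissible $\tau \in \Omega_h$.

There are finitely many vectors $h$ as in (2). Multiplication by any sufficiently large integer maps a given non-empty open subset of $\bbT$ onto $\bbT$. We can therefore choose integers $m_h \equiv 1 \pmod{n \ell}$ one at a time, the first being $1$, so that the open set
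\[
\Omega= \{ \tau \in \bbT : m_h \tau \in \Omega_h \text{ for all } h\}
\]
is non-empty. It is contained in one of the $\Omega_h$, and $h_0$ and $h_w$ are non-zero. So Theorem \ref{big} provides an admissible $\tau \in \Omega$ such that $M= M_\tau$ has full monodromy. By the last assertion of Proposition \ref{motive}, each $h$ is a Hodge vector of $M$.
\endproof

\begin{proof}[Proof of Theorem \ref{mainintro} and Corollary \ref{stable}]
Given $d$, let $p$ be the least prime such that $2w(p-1) \geq d$, and let $\delta= 2w(p-1)- d$. By the prime number theorem, $\delta/d \to 0$ as $d \to \infty$. So for $d$ large in terms of $w$ and $\eta$, we have $p \geq 5$, $\delta \leq p-4$, and
\[
(w-1)(p-1)= \frac{w-1}{2w}(d+ \delta) \leq \left( \frac{w-1}{2w}+ \eta \right) d.
\]
Theorem \ref{main} now applies. For the corollary, take $\eta= 1/(4w)$, and note that each outer entry, divided by the sum of all the entries, tends to $1/2$ as $N \to \infty$.
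\end{proof}

The example in the introduction is the case $w=10$, $p=5$, $\delta=0$ of Theorem \ref{main}.

\begin{rmk}\label{rigid}
Suppose that $M$ has full monodromy and that one of its Hodge vectors has a gap. Suppose also that, after a finite extension of $F$, it is the fibre at a rational point of a family of motives over a smooth geometrically connected variety. By Griffiths transversality, the step of the Hodge filtration at the gap is a flat sub-bundle, so the geometric monodromy group preserves a proper non-zero subspace. This group is normalized by the Galois image of the fibre, and hence by $\GL_d$. It therefore consists of scalars, and it is finite, because the determinant of a local system of geometric origin has finite order. So none of the motives of Theorem \ref{main} can be obtained by specializing a family with infinite monodromy.
\end{rmk}

\end{document}
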